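\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Weyl's law and completeness of the Oseledets splitting]{Weyl's law and completeness of the Oseledets splitting for the stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Floquet theorem for the linearized two-dimensional Navier--Stokes equations with non-degenerate additive noise. The Lyapunov exponents obey a Weyl law, the Oseledets spaces span a dense subspace, and every solution is the sum of its Oseledets components. As an application, we show that no other solution of the nonlinear equation approaches the stationary one faster than exponentially, and we find the exact asymptotics of every orbit in the stable manifold.
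\end{abstract}

\maketitle

\section*{Introduction}

Multiplicative ergodic theorems provide the spectral theory of linearized random dynamics. The theorem of Oseledets \cite{Ose68} was extended to compact operators by Ruelle \cite{Rue82a} and Ma\~n\'e \cite{Man83}, and further in \cite{LL10,GTQ14}. Ghani Varzaneh and Riedel \cite{GVR23} constructed the Oseledets splitting on measurable fields of Banach spaces and used it to build stable and unstable manifolds. For a single Hilbert space, the result reads as follows.

\begin{theorem}[\cite{Rue82a,GTQ14,GVR23}]\label{thm:MET}
Let $\psi$ be a strongly measurable compact linear cocycle on a separable Hilbert space $H$, over an invertible ergodic base, with $\log^+\|\psi_\omega\|$ integrable. Let $s_k$ denote the $k$-th singular value. Then the limits
\[
\lambda_k=\lim_{n\to\infty}\frac1n\log s_k(\psi^n_\omega)\in[-\infty,\infty)
\]
exist almost surely and are constant. If $\mu_1>\mu_2>\dots$ are their distinct finite values, there are equivariant splittings
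\[
H=E^1_\omega\oplus\dots\oplus E^i_\omega\oplus\Big\{v:\ \limsup_{n\to\infty}\frac1n\log\|\psi^n_\omega v\|<\mu_i\Big\}.
\]
The dimension of $E^i_\omega$ is the multiplicity of $\mu_i$. Its non-zero vectors have growth rate $\mu_i$ forward and $-\mu_i$ backward in time.
\end{theorem}

In infinite dimensions this is only part of a spectral theorem. It does not say how fast $\lambda_k$ tends to $-\infty$, nor whether the spaces $E^i_\omega$ span $H$. It also leaves room for \emph{small solutions}: non-zero solutions which decay faster than every exponential and are invisible to the splitting. These questions have no general answer, since all exponents may equal $-\infty$, cf.\ \cite{BC08}.

We answer them for the Navier--Stokes equations on $\T^2=\R^2/(2\pi\Z)^2$, written in vorticity form as
\begin{equation}\label{eq:NS}
dw+\big(\nu Aw+B(w,w)\big)\,dt=g\,dt+dW,\qquad W=\sum_{n\ge1}\sigma_n\beta_nf_n .
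\end{equation}
Here $A=-\Delta$ acts on functions of mean zero, $B(f,v)=(\nabla^\perp\Delta^{-1}f)\cdot\nabla v$, the $\beta_n$ are independent Brownian motions, and $(f_n)$ is a real orthonormal eigenbasis of $A$ with eigenvalues $a_1\le a_2\le\dots$. The following is assumed throughout.

\begin{assumption}\label{ass}
We have $\nu>0$, $g\in H^3$, $\sum_na_n^3\sigma_n^2<\infty$, and $\sigma_n\ge cn^{-\gamma}$ for some $c,\gamma>0$.
\end{assumption}

The viscosity and the noise may be arbitrarily small, and the force arbitrarily large. Let $w$ be the stationary solution of \eqref{eq:NS} and let $J_{s,t}$ be the solution operator of
\begin{equation}\label{eq:lin}
\partial_tv+\nu Av+B_wv=0,\qquad B_wv:=B(w,v)+B(v,w),
\end{equation}
on the space $H$ of square integrable functions of mean zero. Theorem \ref{thm:MET} applies to $J_{0,1}$. Our first main result combines Theorems \ref{thm:weyl} and \ref{thm:floquet} below.

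\begin{theorem}\label{thm:intro1}
The cocycle $J$ has the following properties, of which (ii)--(iv) hold on a single set of full measure.
\begin{itemize}
\item[(i)] (Weyl law) For every $\varepsilon>0$,
\[
\lambda_k=-\frac{\nu}{\pi}\,k+O\big(k^{1/2+\varepsilon}\big).
\]
\item[(ii)] (Completeness) The sum of the spaces $E^i_\omega$, $i\ge1$, is dense in $H$.
\item[(iii)] (Floquet expansion) Let $v^i\in E^i_\omega$ be the Oseledets components of $v\in H$. For every $t>0$,
\[
J_{0,t}v=\sum_{i\ge1}J_{0,t}v^i .
\]
The series converges exponentially fast, uniformly for $\|v\|\le1$.
\item[(iv)] (No small solutions) For every $v\ne0$, the limit $\lim_{t\to\infty}\frac1t\log\|J_{0,t}v\|$ is finite.
\end{itemize}
\end{theorem}

We now compare this with earlier work. Completeness of Floquet solutions is a classical problem for parabolic equations, and it is delicate already for time-periodic coefficients \cite{Kuc93}. It holds for scalar equations in one space dimension \cite{CLM95}. The abstract criteria ask for gaps in the spectrum of $A$ which are large compared with the perturbation. For \eqref{eq:lin} the perturbation has size $\sqrt{a_k}$ at level $k$, and $A$ has no gaps of that size. Without such gaps small solutions do occur, see \cite{EKZ13} for abstract periodic equations and \cite{Row25} for advection--diffusion equations.

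For the Navier--Stokes equations, trace inequalities bound $\lambda_1+\dots+\lambda_k$ from above \cite{Rue82b,Lie84,CF85}. Lower bounds are recent. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY24} proved $\lambda_1>-\infty$ for noise with power law amplitudes. Lian, Liu and Lu \cite{LLL26} and Punshon-Smith and Rosati \cite{PSR26} then proved unique ergodicity of the projective process, and \cite{PSR26} shows that each deterministic non-zero initial vector almost surely has growth rate $\lambda_1$. Assumption \ref{ass} covers the noise of all three papers. Their results concern the top exponent and initial vectors which are independent of the future noise. Theorem \ref{thm:intro1} describes the whole spectrum, and (iii) and (iv) hold for all initial vectors at once. This matters because a small solution would depend on the entire future.

The proof rests on one estimate, Theorem \ref{thm:trans}. Take two $k$-dimensional spaces, one determined by the past and one by the future. If their frequencies are polynomial in $k$, then a short interval of noise makes the pairing between them invertible, with a bound on the inverse which is also \emph{polynomial} in $k$. Noise has been used to create transversality in the stability theory of Lyapunov exponents \cite{FGTQ19}, where the operators themselves are perturbed by Gaussian operators. Here only the coefficient $w$ is random. We bound the logarithmic derivative of a determinant by complex analysis, in the spirit of Bourgain's approach to Wegner estimates \cite{Bou09}, and recover the inverse matrix from these derivatives by commutators. The pathwise use of the roughness of the noise in this step goes back to \cite{MP06,HM11}. Qualitative irreducibility of the Lie algebra generated by the operators $B_f$ was studied in \cite{BPS24,LLL26,PSR26}. We need polynomial bounds, and we obtain them from commutators of length at most five.

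Our second main result concerns the nonlinear equation. Stable manifold theorems such as that of \cite{GVR23} bound the distance between two orbits from above. For the unforced deterministic equations, Foias and Saut \cite{FS84} proved that every non-zero solution decays at an exact rate given by an eigenvalue of the Stokes operator. The same holds for \eqref{eq:NS}, with Lyapunov exponents in place of eigenvalues. The precise statement is Theorem \ref{thm:stable}.

\begin{theorem}
Almost surely, the following holds for every solution $\tilde w\ne w$ of \eqref{eq:NS} with the same noise. If $\tilde w(t)-w(t)\to0$ at least exponentially fast, then there are $i\ge1$ and $u\in E^i_\omega\setminus\{0\}$ such that
\[
\tilde w(t)-w(t)=J_{0,t}u+o(\|J_{0,t}u\|)\qquad\text{as }t\to\infty.
\]
In particular, the strong stable manifolds of $w(0)$ have only the point $w(0)$ in common.
\end{theorem}

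Section \ref{sec:trans} contains the transversality estimate. The Weyl law and the Floquet expansion are derived from it in Section \ref{sec:weyl}, and Section \ref{sec:stable} treats the nonlinear equation.

\subsection*{Notation}

\begin{itemize}
\item $\T^2$ carries normalized Lebesgue measure. $H^s$ is the real Sobolev space of functions of mean zero, with norm $\|f\|_s=\|A^{s/2}f\|$, and $H=H^0$. We complexify when needed. Then $(\cdot,\cdot)$ is the \emph{bilinear} extension of the scalar product and $*$ denotes the transpose. Counting lattice points gives $a_k\le k$ and $a_k=k/\pi+O(k^{1/2})$.

\item We identify $\R^2$ with $\mathbb C$, so that $\xi^\perp=i\xi$. For $\xi\in\Z^2\setminus\{0\}$ let $e_\xi(x)=e^{i\xi\cdot x}$ and $B_\xi=B_{e_\xi}$. Then
\[
B_je_\xi=b(j,\xi)e_{j+\xi},\qquad b(j,\xi)=(j^\perp\cdot\xi)\big(|j|^{-2}-|\xi|^{-2}\big),
\]
and we set $b(j,0)=0$. The operator $T_{\xi',\xi}$ maps $e_\xi$ to $e_{\xi'}$ and all other modes to $0$.

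\item We use the standard product estimates
\begin{equation}\label{eq:B}
\begin{gathered}
\|B(f,v)\|+\|B_fv\|+\|B_f^*v\|\le C\|f\|_1\|v\|_1,\\
\|B_fv\|_{s-1}+\|B_f^*v\|_{s-1}\le C\|f\|_3\|v\|_s\quad(s=0,1,2,3),
\end{gathered}
\end{equation}
and $|(B_fv,v)|\le C\|f\|_3\|v\|^2$ for real $f,v$. By the first of these, $J_{s,t}$ is defined for every complex path $w\in L^2([s,t];H^1)$, depends holomorphically on it, and has norm at most $\exp(C\int_s^t\|w\|_1^2)$.

\item Equation \eqref{eq:NS} is pathwise well posed in $H$ and has a unique stationary measure, which is mixing. The stationary solution is continuous in $H^3$ and satisfies
\begin{equation}\label{eq:mom}
\E\sup_{0\le t\le1}\|w(t)\|_3^p<\infty\qquad\text{for all }p,
\end{equation}
see \cite[Chapters 2 and 3]{KS12}. We let $\P$ be its law on $\Omega=C(\R;H)$ and $\theta_t$ the shift. The increments of $W$ are functions of the path $\omega=w$.

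\item $Q(v)=\|v\|_1^2/\|v\|^2$ is the Dirichlet quotient. For a subspace $V$ we put $Q(V)=\sup_{v\in V\setminus\{0\}}Q(v)$. Dimensions of random subspaces are always deterministic.

\item Constants $C,c>0$, also in exponents, may change from line to line. They depend only on the data of \eqref{eq:NS} and on parameters which have been fixed. Events depending on a parameter $N$ are called \emph{rare} if their probability is $O(N^{-p})$ for every $p$, uniformly in $k$ and in the subspaces under consideration.
\end{itemize}

\section{Transversality of past and future}\label{sec:trans}

We start with two deterministic estimates. The first goes back to \cite{BT73}. Set
\[
Z(t)=C\big(1+\|w(t)\|_3^2\big)
\]
with a sufficiently large constant $C$.

\begin{lemma}\label{lem:dir}
Let $v(t)=J_{s,t}v$ with $v\in H\setminus\{0\}$. For $t>s$ we have $v(t)\neq0$ and
\begin{equation}\label{eq:dir}
\frac{d}{dt}Q(v(t))\le ZQ(v(t)),\qquad\Big|\frac{d}{dt}\log\|v(t)\|+\nu Q(v(t))\Big|\le Z .
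\end{equation}
If $(t-s)\sup_{[s,t]}Z\le1$, then $\|v(t)\|_3\le C(t-s)^{-3/2}\|v\|$. The same statements hold, in reversed time, for the adjoint solutions $\phi(s)=J_{s,t}^*\phi$.
\end{lemma}

\begin{proof}
As long as $v(t)\ne0$, put $u=v(t)/\|v(t)\|$. Then
\[
Q'=-2\nu\|(A-Q)u\|^2-2\big((A-Q)u,B_wu\big)\le\frac1{2\nu}\|B_wu\|^2\le ZQ .
\]
The second inequality in \eqref{eq:dir} is the energy identity. Together they bound $\log\|v(t)\|$ from below, so $v(t)$ never vanishes. By \eqref{eq:B},
\[
\frac d{dt}\|v\|_r^2+\nu\|v\|_{r+1}^2\le Z\|v\|_r^2\qquad(r=0,\dots,3).
\]
Multiply by $(c(t-s))^r$ with $c$ small and sum over $r$ to get the smoothing estimate. The adjoint equation satisfies the same bounds.
\end{proof}

\subsection{Observability}

For the rest of this section $N$ is large and
\[
\delta=N^{-2},\qquad I=[\delta/3,2\delta/3].
\]
A path is \emph{regular} if $\|w(t)\|_3\le N^{1/2}$ on $[0,\delta]$. By \eqref{eq:mom}, non-regular paths are rare.

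\begin{definition}
A \emph{configuration} consists of two real orthonormal systems $v_1,\dots,v_k$ and $\phi_1,\dots,\phi_k$ with $k\le N$, whose spans satisfy $Q\le N$, and a complex $k\times k$ matrix $(c_{ab})$ of Hilbert--Schmidt norm one. We put $v_a(t)=J_{0,t}v_a$, $\phi_b(t)=J_{t,\delta}^*\phi_b$ and
\[
\av{X}_t=\sum_{a,b}c_{ab}\big(Xv_a(t),\phi_b(t)\big),\qquad P_t(\xi,\xi')=\av{T_{\xi',\xi}}_t .
\]
\end{definition}

Configurations may depend on the whole path. For a regular path, Lemma \ref{lem:dir} shows that both systems stay almost orthonormal on $[0,\delta]$, and that on $I$
\begin{equation}\label{eq:reg}
\|v_a\|_3+\|\partial_tv_a\|_1+\|\phi_b\|_3+\|\partial_t\phi_b\|_1\le N^C .
\end{equation}
Hence, for $t\in I$,
\begin{equation}\label{eq:P}
\begin{gathered}
\sum_{\xi,\xi'}|P_t(\xi,\xi')|^2\ge\frac12,\qquad\sum_{\xi,\xi'}|\xi|^6|\xi'|^6|P_t(\xi,\xi')|^2\le N^C,\\
\sup_l\sum_\xi|\xi|^3|\xi+l|^3|P_t(\xi,\xi+l)|\le N^C .
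\end{gathered}
\end{equation}
Our goal is to show that the functions $\av{B_j}$ cannot all be small. A \emph{shift of size $\Lambda$} is an operator $Xe_\xi=x(\xi)e_{\xi+l}$ with $|l|\le\Lambda$, $|x(\xi)|\le\Lambda|\xi|^3$ and $x(-l)=0$.

\begin{lemma}\label{lem:rough}
Let $\tau\le N^{-6}$. Outside an event whose probability is $O(\tau^p)$ for every $p$, the following holds for regular paths. For all configurations, all $\Lambda\ge N$, all shifts $X$ of size $\Lambda$ and all $0<|j|\le\Lambda$,
\[
\sup_I|\av{[X,B_j]}|\le\Lambda^C\Big(\tau^{-2}\sup_I|\av{X}|+\tau^{1/8}\Big).
\]
\end{lemma}

\begin{proof}
Put $M=\lfloor\tau^{-1/2}\rfloor$ and cover $I$ by at most $\tau^{-1}$ blocks $[s_0,s_0+2M\tau]\subset I$. In a given block let $s_i=s_0+2i\tau$ and
\[
\eta_i=\sqrt{3/2}\;\tau^{-3/2}\int_{s_i}^{s_i+\tau}\big(W(r+\tau)-W(r)\big)\,dr,\qquad 0\le i<M .
\]
These variables are independent copies of $W(1)-W(0)\in H^3$. The numbers $\gamma_{i,n}=\sigma_n^{-1}(\eta_i,f_n)$ are standard Gaussian, and $\E\,\gamma_{i,n}\eta_i=\sigma_nf_n$. Moment bounds for independent sums in a Hilbert space show that, outside an event of probability $O(\tau^p)$,
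\begin{equation}\label{eq:emp}
|\gamma_{i,n}|+\|\eta_i\|_3\le\tau^{-1/8},\qquad\Big\|\frac1M\sum_i\gamma_{i,n}\eta_i-\sigma_nf_n\Big\|_3\le\tau^{1/8}
\end{equation}
for all blocks and all $n\le\tau^{-1}$. The rest of the proof is deterministic.

We have
\[
\frac d{dt}\av X_t=-\nu\av{[X,A]}_t-\av{[X,B_{w(t)}]}_t .
\]
The operators $X$ and $[X,A]$ lose three and four derivatives. So \eqref{eq:B} and \eqref{eq:reg} give, for $s,t\in I$,
\begin{gather*}
|\av{[X,A]}_t-\av{[X,A]}_s|\le\Lambda^C|t-s|,\qquad|\av{[X,B_f]}_t|\le\Lambda^C\|f\|_1,\\
|\av{[X,B_f]}_t-\av{[X,B_f]}_s|\le\Lambda^C\|f\|_3|t-s| .
\end{gather*}
By \eqref{eq:NS}, $w-W$ is Lipschitz in $H^1$ with constant $CN$. Therefore
\[
\av X_{s_i+2\tau}-2\av X_{s_i+\tau}+\av X_{s_i}=-\sqrt{2/3}\;\tau^{3/2}\av{[X,B_{\eta_i}]}_{s_i}+O(\Lambda^C\tau^2).
\]
For every $t$ in the block it follows that
\[
|\av{[X,B_{\eta_i}]}_t|\le C\tau^{-3/2}\sup_I|\av X|+\Lambda^C\tau^{3/8}.
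\]
Multiplying by $\gamma_{i,n}$, averaging over $i$ and using \eqref{eq:emp}, we get
\[
\sigma_n|\av{[X,B_{f_n}]}_t|\le C\tau^{-2}\sup_I|\av X|+\Lambda^C\tau^{1/8}.
\]
Now $e_j$ is a combination of the $f_n$ with $n\le C\Lambda^2$, and $\sigma_n\ge cn^{-\gamma}$. This proves the claim if $C\Lambda^2\le\tau^{-1}$. Otherwise the claim is trivial.
\end{proof}

\begin{definition}
A family of operators indexed by finitely many wave vectors is \emph{controlled} if for every $m$ there is an $m'$ with the following property. Outside a rare event, every configuration with
\begin{equation}\label{eq:hyp}
\sup_I|\av{B_j}|\le N^{-m'}\qquad\text{for all }0<|j|\le N^{m'}
\end{equation}
satisfies $\sup_I|\av X|\le N^{-m}$ for all members $X$ of the family whose indices have length at most $N^m$.
\end{definition}

Taking for $\tau$ a large negative power of $N$ in Lemma \ref{lem:rough}, we obtain the following rule. If a family of shifts $X$, of size polynomial in the indices, is controlled, then so is the family $[X,B_j]$. Since $|b(j,\xi)|\le|j||\xi|$, the rule can be applied three times starting from $X=B_j$. By the Jacobi identity, all commutators of at most four operators $B_j$ are controlled.

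For $l\in\Z^2$ define
\[
Y_le_\xi=\frac{(\xi+l)^2}{\bar\xi}\,e_{\xi+l},
\]
and let $\bar Y_l$ be the shift with the complex conjugate coefficients.

\begin{lemma}\label{lem:Y}
The families $[Y_l,Y_{l'}]$ and $[\bar Y_l,\bar Y_{l'}]$ are controlled.
\end{lemma}

\begin{proof}
Let $|q|\ge4(|l|+1)$ and write $\xi'=\xi+l$, $L=|\xi|+|l|$. The commutator $[B_{l-q},B_q]$ maps $e_\xi$ to $S(\xi)e_{\xi'}$, where
\[
S(\xi)=b(l-q,\xi+q)\,b(q,\xi)-b(q,\xi+l-q)\,b(l-q,\xi).
\]
We have $|j^\perp\cdot\xi|\le\min(|j|,|\xi|)|j+\xi|$ and $\big||\xi|^2-|j|^2\big|\le2\max(|j|,|\xi|)|j+\xi|$. Hence
\[
|b(j,\xi)|\le\frac{2|j+\xi|^2}{|j||\xi|},\qquad\text{and so}\qquad|q|\,|S(\xi)|\le CL^2\quad\text{for all }\xi .
\]
If $L\le|q|/4$, then
\begin{align*}
b(q,\xi)&=-\frac{q^\perp\cdot\xi}{|\xi|^2}+O\big(L|q|^{-1}\big),\\
b(l-q,\xi+q)&=\frac{((l-q)^\perp\cdot\xi')\,(\xi'\cdot(2q+\xi-l))}{|l-q|^2|\xi+q|^2}=-\frac{2(q^\perp\cdot\xi')(q\cdot\xi')}{|q|^4}+O\big(L^3|q|^{-3}\big).
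\end{align*}
The leading term of the product is odd in $q$. The second product in $S$ is obtained from the first by replacing $q$ with $l-q$. Writing $q=|q|e^{i\vartheta}$, we find
\begin{equation}\label{eq:asym}
|q|\,S(\xi)=\frac{2\operatorname{Im}(e^{-i\vartheta}\xi)\operatorname{Im}(e^{-2i\vartheta}\xi'^2)}{|\xi|^2}+O\big(L^3|q|^{-1}\big).
\end{equation}
By the crude bound above, \eqref{eq:asym} also holds for $L>|q|/4$.

The main term in \eqref{eq:asym} is a combination of $e^{\pm i\vartheta}$ and $e^{\pm3i\vartheta}$. The coefficient of $e^{-3i\vartheta}$ is $-\xi'^2/(2\bar\xi)$. For a large integer $R$ let $q$ run through $R$, $R(1+i)$, $Ri$, $R(-1+i)$ and set
\[
Y^R_l=-\frac12\sum_qe^{3i\vartheta}|q|\,[B_{l-q},B_q].
\]
The coefficients of $Y_l^R$ are $O(L^2)$, and they differ from those of $Y_l$ by $O(L^3/R)$. So for $|l|,|l'|\le\Lambda$ the coefficients of $[Y_l^R,Y_{l'}^R]-[Y_l,Y_{l'}]$ are at most $C\Lambda^C|\xi|^5/R$. By \eqref{eq:P},
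\[
\big|\av{[Y_l^R,Y_{l'}^R]}_t-\av{[Y_l,Y_{l'}]}_t\big|\le(N\Lambda)^C/R .
\]
The operator $[Y^R_l,Y^R_{l'}]$ is a combination of commutators of four $B_j$, with coefficients $O(R^2)$. Choosing for $R$ a large power of $N$ proves the claim. For $\bar Y$, replace $e^{3i\vartheta}$ by $e^{-3i\vartheta}$.
\end{proof}

\begin{lemma}\label{lem:units}
The family $T_{\xi',\xi}$ is controlled.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\kappa(\zeta)=\zeta^2/\bar\zeta$ and $\kappa(0)=0$. This function is odd. With $\xi'=\xi+l$ we have
\[
[Y_{l-q},Y_q]e_\xi=\frac{\xi'^2}{\bar\xi}\big(\kappa(\xi+q)+\kappa(q-\xi')\big)e_{\xi'}.
\]
Substituting $-\xi'$ for $\xi$ in the second term gives
\begin{equation}\label{eq:conv}
\av{[Y_{l-q},Y_q]}_t=\sum_\xi h(\xi)\kappa(\xi+q),\qquad h(\xi):=\frac{\xi'^2}{\bar\xi}P_t(\xi,\xi')-\frac{\xi^2}{\bar\xi'}P_t(-\xi',-\xi),
\end{equation}
where $h(\xi)=0$ if $\xi=0$ or $\xi'=0$. Fix $t\in I$ and $l$, and put $\Lambda=N+|l|$. We claim that, for small $\eta>0$,
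\begin{equation}\label{eq:deconv}
\max_{|q|\le1/\eta}\big|\av{[Y_{l-q},Y_q]}_t\big|\le\eta\quad\Longrightarrow\quad\sup_\xi|h(\xi)|\le\Lambda^C\eta^{1/32}.
\end{equation}

Let $u=\sum h(\xi)e^{-i\xi\cdot x}$ and consider the distribution $\mathcal K=\sum\kappa(\zeta)e^{i\zeta\cdot x}$. By \eqref{eq:P}, $\sum|\xi||h(\xi)|\le\Lambda^C$, so $u$ is bounded and Lipschitz with constant $\Lambda^C$. The numbers \eqref{eq:conv} are the Fourier coefficients of $u\mathcal K$, and they are at most $\Lambda^C(1+|q|)$ for all $q$.

Since $\bar\zeta\kappa(\zeta)=\zeta^2$, the distribution $\partial_x\mathcal K$ is a non-zero multiple of $\partial_{\bar x}^2\delta_0$, where $\partial_x,\partial_{\bar x}$ are the Wirtinger derivatives. Thus, away from the origin, $\bar{\mathcal K}$ is an elliptic function whose only pole is a triple pole at $0$. It has three zeros, counted with multiplicity. At distance at least $\rho/2$ from the pole and the zeros we therefore have
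\[
|\mathcal K|\ge c\rho^3,\qquad|\mathcal K|+|\nabla\mathcal K|\le C\rho^{-4}.
\]
Let $r=\eta^{1/4}$ and $\rho=\eta^{1/32}$, and let $x$ have distance at least $\rho$ from these points. Test $u\mathcal K$ against a smooth bump of mass one and width $r$ centered at $x$. The frequencies $|q|\le1/\eta$ contribute at most $C\eta r^{-2}$. The others contribute at most $\Lambda^C\eta$, by the rapid decay of the Fourier coefficients of the bump. Hence $|u(x)\mathcal K(x)|\le\Lambda^C\rho^{-4}r$, and so $|u(x)|\le\Lambda^C\rho^{-7}r=\Lambda^C\rho$. As $u$ is Lipschitz, a bound of the same form holds on all of $\T^2$. This proves \eqref{eq:deconv}.

\emph{Step 2.} The same argument applied to $\bar Y$ bounds
\[
\frac{\bar\xi'^2}{\xi}P_t(\xi,\xi')-\frac{\bar\xi^2}{\xi'}P_t(-\xi',-\xi).
\]
Together with $h(\xi)$, this gives two linear forms in $P_t(\xi,\xi')$ and $P_t(-\xi',-\xi)$. Their determinant is $\xi\bar\xi'-\bar\xi\xi'$, which has modulus $2|\xi^\perp\cdot\xi'|$. By Lemma \ref{lem:Y} and \eqref{eq:deconv}, the family of all $T_{\xi',\xi}$ with $\xi,\xi'$ not collinear is controlled.

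\emph{Step 3.} Let $\xi,\xi'$ be collinear and $j=R\xi^\perp$ with an integer $R\ge2$. Then $b(j,\xi)=R-R^{-1}$, the vectors $\xi'$ and $\xi+j$ are not collinear, and
\[
[T_{\xi',\xi+j},B_j]=b(j,\xi)\,T_{\xi',\xi}-b(j,\xi')\,T_{\xi'+j,\xi+j}.
\]
The left-hand side is controlled by Step 2 and Lemma \ref{lem:rough}. By \eqref{eq:P}, the last term contributes at most $N^C|\xi||\xi'|R^{-5}$. We conclude by choosing for $R$ a large power of $N$.
\end{proof}

\begin{proposition}\label{prop:obs}
There is an $m_0$ such that, outside a rare event, every configuration admits $t\in I$ and $n\le N^{m_0}$ with $|\av{B_{f_n}}_t|\ge N^{-m_0}$.
\end{proposition}

\begin{proof}
By the first line of \eqref{eq:P}, there are $|\xi|,|\xi'|\le N^C$ with $|P_t(\xi,\xi')|\ge N^{-C}$. By Lemma \ref{lem:units}, condition \eqref{eq:hyp} must fail for a suitable fixed $m'$. It remains to expand $e_j$ in the basis $(f_n)$.
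\end{proof}

\subsection{Local perturbations of the path}

Next we perturb the noise so that $w$ changes only inside a short interval. The perturbation is removed in finite time by a feedback on a growing number of modes. This device is known from control theory \cite{LR95,CN17}.

\begin{lemma}\label{lem:pert}
Let $n\ge1$ and let $I'\subset I$ be an interval of length $\tau\le(N+n)^{-C}$. There is a function $\chi\ge0$, supported in $I'$ with $\int\chi=\tau/4$, and for every regular path $w$ there is a family of complex paths $(w^z)_{|z|<2}$, with the following properties.
\begin{itemize}
\item[(i)] $w^z=w$ outside $I'$, and $w^z$ is real for real $z$.
\item[(ii)] The map $z\mapsto w^z$ is holomorphic with values in the unit ball of $L^2([0,\delta];H^1)$. For $|z|\le1$,
\[
\int\|\partial_zw^z-\chi f_n\|_1\,dt\le(N+n)^C\tau^{3/2}.
\]
\item[(iii)] For every Borel set $\mathcal A\subset\Omega$ and every $z\in[-1,1]$,
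\[
\P(\mathcal A)\le\P(w\text{ regular},\ w^z\in\mathcal A)+\P(w\text{ not regular})+\tau^{-C}|z| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Write $I'=[t_0,t_1]$ and let $\chi$ be the tent function of height one on the first half of $I'$. Put $\Lambda(t)=(t_1-t)^{-1}$ and let $\mathsf P(t)$ be the projection onto the modes $|\xi|\le\Lambda(t)$. We set $w^z=w+z\chi f_n+r$ on $[t_0,t_1)$, where $r(t_0)=0$ and
\[
\partial_tr+\nu Ar+\Lambda^2\mathsf Pr=-B_{w+z\chi f_n}r-B(r,r)-z\chi\,(\nu Af_n+B_wf_n)-z^2\chi^2B(f_n,f_n).
\]
Let $\mathcal Y=L^\infty(I';H)\cap L^2(I';H^1)$. By the energy estimate, the inverse of the operator on the left maps $L^1(I';H)$ to $\mathcal Y$ with norm at most $C$. We measure the right-hand side in $L^1(I';H)$ by means of \eqref{eq:B}. The linear term is at most $(N+n)^C\tau^{1/2}\|r\|_{\mathcal Y}$, the quadratic term at most $C\|r\|_{\mathcal Y}^2$, and the source at most $(N+n)^C\tau|z|$. The contraction principle gives a solution which is holomorphic in $z$ and satisfies
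\[
\|r\|_{\mathcal Y}\le(N+n)^C\tau|z|.
\]
Cauchy's estimate now yields (ii).

On the second half of $I'$ we have $\chi=0$. Since $\|r\|$ is small and $\|w\|_1^2\le N\ll\Lambda^2$,
\[
\frac d{dt}\|r\|^2\le-\nu\|r\|_1^2-2\Lambda^2\|\mathsf Pr\|^2+C\|w\|_1^2\|r\|^2\le-c\Lambda^2\|r\|^2 .
\]
Thus $\|r(t)\|\le|z|\exp(-c(\Lambda(t)-2/\tau))$ there. In particular $r(t)\to0$ as $t\to t_1$, and (i) defines a continuous path.

For real $z$, the path $w^z$ solves \eqref{eq:NS} with the additional force
\[
F=z\chi'f_n-\Lambda^2\mathsf Pr\qquad\text{on }I'.
\]
The lower bound on the noise amplitudes and the decay of $r$ give
\[
\int_{I'}\sum_i\sigma_i^{-2}(F,f_i)^2\,dt\le\tau^{-C}z^2 .
\]
The construction is causal. For an arbitrary path, we run it until $\|w\|_3$ first exceeds $N^{1/2}$ in $[0,\delta]$ and put $F=0$ afterwards. Then $F$ is adapted and obeys the same bound. By Girsanov's theorem and Pinsker's inequality, adding $F$ to \eqref{eq:NS} changes the law of the path by at most $\tau^{-C}|z|$ in total variation. If $w$ is regular, the new path is $w^z$ by pathwise uniqueness. This proves (iii).
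\end{proof}

\begin{lemma}\label{lem:landau}
Let $D$ be holomorphic on $\{|z|<2\}$ with $|D|\le e^L$, where $L\ge1$, and let $\lambda>0$. The set of all $z\in[-\frac12,\frac12]$ with $|D(z)|\ge e^{-L}$ and $|D'(z)|\ge\lambda|D(z)|$ has Lebesgue measure at most $CL^2/\lambda$.
\end{lemma}

\begin{proof}
We may assume that the set is not empty and that $\lambda\ge CL$. By Jensen's formula, $D$ has at most $CL$ zeros $z_i$ in the closed unit disc. The Borel--Carath\'eodory inequality, applied after dividing out these zeros, gives
\[
\frac{D'}{D}=\sum_i\frac1{z-z_i}+O(L)\qquad\text{for }|z|\le\tfrac12.
\]
So each point of the set lies within distance $CL/\lambda$ of some $z_i$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:trans}
For every $p$ there is an $m$ such that the following holds for all large $N$. Let $V,V'\subset H$ be random subspaces of the same dimension $k\le N$ which are measurable functions of the restriction of $w$ to $\R\setminus(0,N^{-2})$. Then
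\[
\P\Big(Q(V)\le N,\ Q(V')\le N,\ \min_{v\in V,\,\|v\|=1}\ \max_{\phi\in V',\,\|\phi\|=1}(J_{0,N^{-2}}v,\phi)\le N^{-m}\Big)\le N^{-p}.
\]
\end{theorem}

\begin{proof}
Choose orthonormal bases $(v_a)$ and $(\phi_b)$ of $V$ and $V'$ with the same measurability. Let $M_{ba}=(J_{0,\delta}v_a,\phi_b)$ and $\epsilon=N^{-m}$. The minimum in the statement is the least singular value $s_k(M)$.

The polynomial $s\mapsto\det(M+s)$ is monic of degree $k$. So the mean of $s^{-k}\det(M+s)$ over the $k+1$ roots of $s^{k+1}=\epsilon^{k+1}$ equals $1$, and one of these roots satisfies
\begin{equation}\label{eq:det}
|\det(M+s)|\ge\epsilon^k .
\end{equation}
If also $s_k(M)\le\epsilon$, then $\|(M+s)^{-1}\|_{HS}\ge1/(2\epsilon)$. We consider the configuration formed by the two bases and the matrix
\[
(c_{ab})=(M+s)^{-1}/\|(M+s)^{-1}\|_{HS}.
\]

Divide $I$ into intervals $I'$ of equal length $\tau\asymp N^{-m_1}$, where $m_1$ is large compared with the exponent $m_0$ of Proposition \ref{prop:obs}. For each root $s$, each $I'$ and each $n\le N^{m_0}$, let $\mathcal A$ be the set of regular paths which satisfy
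\[
Q(V),Q(V')\le N,\qquad s_k(M)\le\epsilon,\qquad\eqref{eq:det},\qquad\sup_{I'}|\av{B_{f_n}}|\ge N^{-m_0}.
\]
By Proposition \ref{prop:obs}, these sets cover the event in the theorem up to a rare event. Their number is at most $N^C$, where from now on $C$ may depend on $m_0$ and $m_1$, but not on $m$.

Fix one of the sets $\mathcal A$ and a regular path $w$. Let $w^z$ be the family of Lemma \ref{lem:pert} for $I'$ and $n$. The two bases do not depend on $z$, because $w^z=w$ outside $I'$. Hence $D(z)=\det(M(w^z)+s)$ is holomorphic and $|D|\le C^k$. Suppose that $z\in[-1,1]$ and $w^z\in\mathcal A$. By Duhamel's formula,
\[
\frac{D'(z)}{D(z)}=\operatorname{tr}\big((M+s)^{-1}\partial_zM\big)=-\|(M+s)^{-1}\|_{HS}\int_{I'}\av{B_{\partial_zw^z(t)}}_t\,dt,
\]
where all quantities are evaluated on the path $w^z$. This path is regular, so \eqref{eq:reg} applies to it. It shows that $|\av{B_f}_t|\le N^C\|f\|_1$ and that $t\mapsto\av{B_{f_n}}_t$ is Lipschitz, with a constant which is a power of $N$ independent of $m_1$. By Lemma \ref{lem:pert}(ii), the integral has modulus at least $\tau N^{-m_0}/8$ if $m_1$ is large enough. Therefore
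\[
|D(z)|\ge\epsilon^k\qquad\text{and}\qquad|D'(z)|\ge N^{-C}\epsilon^{-1}|D(z)| .
\]
Lemma \ref{lem:landau} with $L=Ck\log(1/\epsilon)$ shows that the set of $z\in[-\frac12,\frac12]$ with $w^z\in\mathcal A$ has measure at most $N^C\epsilon\log^2(1/\epsilon)$.

Finally, average Lemma \ref{lem:pert}(iii) over $|z|\le\epsilon^{1/2}$ and use Fubini's theorem. This gives
\[
\P(\mathcal A)\le N^C\epsilon^{1/2}\log^2(1/\epsilon)+\P(w\text{ not regular}).
\]
We sum over the sets $\mathcal A$ and choose $m$ large.
\end{proof}

\begin{remark}\label{rem:sym}
Theorem \ref{thm:trans} is symmetric in $V$ and $V'$, and Lemma \ref{lem:dir} also holds for the adjoint equation. Every consequence of these two statements for $J$ therefore has a counterpart for $J^*$ in reversed time. Reversibility of the process $w$ is not needed.
\end{remark}

\section{Weyl law and completeness}\label{sec:weyl}

\subsection{The Weyl law}

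Fix $\varepsilon\in(0,\frac18]$. For a finite-dimensional space $V$ we write $[J_{s,t}]_V$ for the induced map $H/V\to H/J_{s,t}V$. These maps compose along the orbit of $V$. Moreover,
\[
s_{k+1}(J_{s,t})\le\|[J_{s,t}]_V\|\le\exp\Big(\int_s^tZ\Big)\qquad\text{if }\dim V=k,
\]
because the vectors $y$ with $J_{s,t}y\perp J_{s,t}V$ form a space of codimension $k$.

\begin{lemma}\label{lem:step}
Let $k\le N$ and $T=N^{-1/2}$. Let $V$ be a $k$-dimensional space which is a measurable function of $w|_{(-\infty,0]}$. Outside a rare event, $Q(V)\le N$ implies
\[
Q(J_{0,T}V)\le a_k+N^{1/2+\varepsilon}\qquad\text{and}\qquad\|[J_{0,T}]_V\|\le\exp\big(-\nu a_kT+N^\varepsilon\big).
\]
\end{lemma}

\begin{proof}
Put $R=N^{\varepsilon/2}$. Outside a rare event, $Z\le R$ on $[0,T]$. Note that $a_kT^2\le1$, so that $a_kTe^{\pm RT}=a_kT+O(R)$.

Let $L_k=\operatorname{span}(f_1,\dots,f_k)$, $\delta=(2N)^{-2}$ and $V'=J_{\delta,T}^*L_k$. This space depends only on $w|_{[\delta,T]}$. By Lemma \ref{lem:dir}, $Q(V')\le2N$ and
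\[
\|J^*_{\delta,T}\phi\|\ge e^{-\nu a_kT-CR}\|\phi\|\qquad\text{for }\phi\in L_k .
\]
We apply Theorem \ref{thm:trans} with $2N$ in place of $N$. For every $m$ we have $(2N)^{-m}\ge e^{-R}$ once $N$ is large. So, outside a rare event, the pairing $(J_{0,\delta}v,\phi)$ between $V$ and $V'$ has least singular value at least $e^{-R}$.

For $v\in V$ it follows that $\|J_{0,T}v\|\ge e^{-\nu a_kT-CR}\|v\|$. On the other hand, \eqref{eq:dir} shows that the Dirichlet quotient of a solution on $(0,T]$ is at least $e^{-RT}$ times its final value. Hence
\begin{equation}\label{eq:final}
\|J_{0,T}y\|\le\exp\big(-\nu Te^{-RT}Q(J_{0,T}y)+RT\big)\|y\|\qquad\text{for all }y\ne0 .
\end{equation}
Comparing the two bounds gives $Q(J_{0,T}v)\le a_k+CR/T$, which proves the first claim.

For the second claim let $\|y\|=1$. There is a $v\in V$ with $\|v\|\le2e^R$ and $J_{0,\delta}(y-v)\perp V'$. This means that $J_{0,T}(y-v)$ is orthogonal to $L_k$. It is thus zero or has Dirichlet quotient at least $a_k$. By \eqref{eq:final}, $\|J_{0,T}(y-v)\|\le e^{-\nu a_kT+CR}$.
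\end{proof}

Iterating the lemma shows that every $k$-dimensional space loses its high frequencies within one unit of time.

\begin{proposition}\label{prop:down}
Let $V$ be a $k$-dimensional space which is a measurable function of $w|_{(-\infty,0]}$. For every $p$, all $t\ge1$ and all $N\ge2k$,
\[
\P\big(Q(J_{0,t}V)>a_k+N^{1/2+\varepsilon}\big)\le C_pN^{-p}.
\]
The same holds for $J^*_{-t,0}V$ if $V$ is a measurable function of $w|_{[0,\infty)}$.
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Put $N_i=2^iN$, $t_0=t$ and $t_{i+1}=t_i-N_i^{-1/2}$, so that $t_i\ge t-\frac12$. Write $Q_i=Q(J_{0,t_i}V)$. We apply Lemma \ref{lem:step} on each interval $[t_{i+1},t_i]$. Outside an event of probability $\sum_iC_pN_i^{-p}$, we have for all $i\ge0$
\[
Q_{i+1}\le N_i\quad\Longrightarrow\quad Q_i\le a_k+N_i^{1/2+\varepsilon}.
\]
For $i\ge1$ the right-hand side is at most $N_{i-1}$. By Lemma \ref{lem:dir} the sequence $(Q_i)$ is almost surely bounded, so the hypothesis holds for all large $i$. Downward induction on $i$ proves the claim. The last statement follows from Remark \ref{rem:sym}.
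\end{proof}

\begin{theorem}\label{thm:weyl}
For every $\varepsilon>0$ there is a constant $C$ such that
\[
\Big|\lambda_k+\frac\nu\pi k\Big|\le Ck^{1/2+\varepsilon}\qquad\text{for all }k\ge1 .
\]
\end{theorem}

\begin{proof}
Fix a deterministic $k$-dimensional space $V$ and let $V_t=J_{0,t}V$. Integrating the tail bound of Proposition \ref{prop:down} gives $\E Q(V_t)\le a_k+Ck^{1/2+\varepsilon}$ for $t\ge1$. By \eqref{eq:dir},
\[
s_k(J_{1,n})\ge\exp\Big(-\int_1^n\big(\nu Q(V_t)+Z(t)\big)\,dt\Big).
\]
Fatou's lemma yields $\lambda_k\ge-\nu a_k-Ck^{1/2+\varepsilon}$.

For the upper bound let $k$ be large, $N=2k$, $T=N^{-1/2}$ and $t_i=1+iT$. By Proposition \ref{prop:down} and Lemma \ref{lem:step}, there are rare events $\mathcal B_i$ such that
\begin{equation}\label{eq:quot}
\log\big\|[J_{t_i,t_{i+1}}]_{V_{t_i}}\big\|\le-\nu a_kT+N^\varepsilon+\nu a_kT\,\mathbf 1_{\mathcal B_i}+\int_{t_i}^{t_{i+1}}Z .
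\end{equation}
The sum of the left-hand sides over $i<n$ bounds $\log s_{k+1}(J_{1,t_n})$ from above. We divide by $nT$ and apply Fatou's lemma to the last two terms. This gives $\lambda_{k+1}\le-\nu a_k+Ck^{1/2+\varepsilon}$. It remains to insert $a_k=k/\pi+O(k^{1/2})$.
\end{proof}

\subsection{The Floquet expansion}

By Theorem \ref{thm:weyl} there are infinitely many Oseledets spaces. Let
\[
\mathcal G=\{k\ge1:\lambda_k>\lambda_{k+1}\}.
\]
The Weyl law also shows that the ratio of consecutive elements of $\mathcal G$ tends to $1$. For $k\in\mathcal G$ with $\lambda_k=\mu_i$, let $U_k=E^1_\omega\oplus\dots\oplus E^i_\omega$, let $F_k$ be the space of vectors with growth rate less than $\lambda_k$, and let $\Pi_k$ be the projection onto $U_k$ along $F_k$. We write $U_k(t)$, $F_k(t)$ and $\Pi_k(t)$ for these objects at $\theta_t\omega$.

The space $F_k$ is a function of $w|_{[0,\infty)}$, and $U_k$ is a function of $w|_{(-\infty,0]}$. To see the latter, consider all $\phi$ for which $\|J_{-t,0}^*\phi\|$ has growth rate less than $\lambda_k$. They form a space of codimension $k$, since the adjoint cocycle has the same singular values. By the backward growth rates in Theorem \ref{thm:MET}, this space is orthogonal to $U_k$, and so it equals $U_k^\perp$. These descriptions also show that, for fixed real $s<t$, almost surely
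\[
J_{s,t}U_k(s)=U_k(t),\qquad J_{s,t}^*F_k(t)^\perp=F_k(s)^\perp,\qquad J_{s,t}\Pi_k(s)=\Pi_k(t)J_{s,t}.
\]

\begin{proposition}\label{prop:proj}
For every $p$ there are $m$ and $C_p$ such that
\[
\P\big(\|\Pi_k\|>N^m\big)\le C_pN^{-p}\qquad\text{for all }k\in\mathcal G\text{ and }N\ge2k .
\]
In particular, almost surely $\|\Pi_k\|$ grows at most polynomially in $k$.
\end{proposition}

\begin{proof}
Let $\delta=N^{-2}$, $V=U_k(0)=J_{-1,0}U_k(-1)$ and $V'=F_k(\delta)^\perp=J^*_{\delta,\delta+1}F_k(\delta+1)^\perp$. By Proposition \ref{prop:down}, $Q(V)\le N$ and $Q(V')\le N$ outside a rare event. Let $\iota,\iota'\colon\R^k\to H$ be isometries onto $V$ and $V'$. Then
\[
\Pi_k(\delta)=J_{0,\delta}\,\iota\,\big(\iota'^*J_{0,\delta}\,\iota\big)^{-1}\iota'^* .
\]
The tail bound follows from Theorem \ref{thm:trans} and stationarity. The last claim follows from the Borel--Cantelli lemma.
\end{proof}

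The next estimates hold for all $k$ with a single random constant.

\begin{proposition}\label{prop:unif}
For all $h,\epsilon>0$ there is an integrable random variable $X\ge0$ such that almost surely, for all $k\in\mathcal G$,
\begin{gather*}
\|\Pi_k\|+\|1-\Pi_k\|\le e^{\epsilon k+X},\qquad\big\|(J_{0,h}|_{U_k})^{-1}\big\|\le e^{(\nu h/\pi+\epsilon)k+X},\\
\|J_{0,h}(1-\Pi_k)\|\le e^{-(\nu h/\pi-\epsilon)k+X}.
\end{gather*}
\end{proposition}

\begin{proof}
It suffices to prove each inequality with $X$ replaced by $\int_0^hZ+X_k$, where $X_k\ge0$ and $\sum_k\E X_k<\infty$.

For the first inequality this follows from Proposition \ref{prop:proj}, which gives $\P(\log\|\Pi_k\|>x)\le Ce^{-cx}$ for $x\ge C\log(2k)$.

For the second, \eqref{eq:dir} allows us to take
\[
X_k=\int_0^h\big(\nu Q(U_k(t))-\nu k/\pi-\epsilon k/h\big)^+dt .
\]
Proposition \ref{prop:down} shows that $\E X_k=O(k^{-2})$.

For the third, note that
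\[
\|J_{0,h}(1-\Pi_k)\|=\|(1-\Pi_k(h))J_{0,h}\|\le\|1-\Pi_k(h)\|\,\big\|[J_{0,h}]_{U_k}\big\| .
\]
The first factor is handled by the first inequality with $\epsilon/2$. For the second factor we apply \eqref{eq:quot} to the spaces $U_k(t)$, on $\lfloor h/T\rfloor$ consecutive intervals of length $T=(2k)^{-1/2}$. This gives
\[
\log\big\|[J_{0,h}]_{U_k}\big\|\le-\frac{\nu h}{\pi}k+Ck^{5/8}+Ck\,\mathbf 1_{\mathcal B}+\int_0^hZ,
\]
where $\P(\mathcal B)=O(k^{-3})$.
\end{proof}

The following theorem completes the proof of Theorem \ref{thm:intro1}.

\begin{theorem}\label{thm:floquet}
On a set of full measure the following holds.
\begin{itemize}
\item[(i)] (Floquet expansion) For every $t>0$,
\[
\limsup_{k\to\infty,\ k\in\mathcal G}\ \frac1k\log\|J_{0,t}-J_{0,t}\Pi_k\|\le-\frac{\nu t}\pi .
\]
\item[(ii)] (Completeness) The space $\bigcup_kU_k$ is dense in $H$.
\item[(iii)] (No small solutions) We have $\bigcap_kF_k=\{0\}$. For every $v\ne0$ the limit $\lim_{t\to\infty}\frac1t\log\|J_{0,t}v\|$ equals $\mu_i$, where $i$ is the first index with $v^i\ne0$.
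\end{itemize}
\end{theorem}

\begin{proof}
For rational $t$, (i) is contained in Proposition \ref{prop:unif}. For other $t$, write $J_{0,t}=J_{h,t}J_{0,h}$ and let $h\uparrow t$ along the rationals.

By (i) at time $-1$, every $J_{-1,0}v$ is the limit of $J_{-1,0}\Pi_k(-1)v\in U_k$. The range of $J_{-1,0}$ is dense, since $J_{-1,0}^*$ is injective by Lemma \ref{lem:dir}. This proves (ii).

If $v\in\bigcap_kF_k$, then $J_{0,1}v=0$ by (i), and so $v=0$. The last claim now follows from Theorem \ref{thm:MET}. It extends from integer to real times because $\|J_{s,t}\|\le\exp\int_s^tZ$ and $\int_n^{n+1}Z=o(n)$.
\end{proof}

\begin{remark}
That all modes are forced was used in Lemmas \ref{lem:rough} and \ref{lem:pert}. The non-local term $B(v,w)$ in \eqref{eq:lin} was used in Lemma \ref{lem:Y}. Our proof therefore does not cover noise acting on finitely many modes, or passive scalars.
\end{remark}

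\section{Stable manifolds}\label{sec:stable}

The solutions of \eqref{eq:NS} on $[0,\infty)$ with the same noise as $w$ are the paths $w+y$, where
\begin{equation}\label{eq:y}
\partial_ty+\nu Ay+B_wy+B(y,y)=0,\qquad y(0)\in H .
\end{equation}

\begin{lemma}\label{lem:y}
Let $y(0)\ne0$. For $t>0$ we have $y(t)\ne0$, and \eqref{eq:dir} holds for $y$, with $Z+C\|y\|_1^2$ in place of $Z$ in the first inequality. For $0\le s\le t$,
\begin{equation}\label{eq:rem}
\int_s^t\|y\|_1^2\,dr+\|y(t)-J_{s,t}y(s)\|\le C\exp\Big(3\int_s^tZ\Big)\|y(s)\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $(B(y,y),y)=0$ and $\|B(y,y)\|\le C\|y\|_1^2$. So the proof of \eqref{eq:dir} applies, and the energy identity bounds the integral in \eqref{eq:rem}. Duhamel's formula bounds the second term.
\end{proof}

To exclude superexponential decay we use the splitting at a level $k$ adapted to the current decay rate of $y$. This is possible because Proposition \ref{prop:unif} is uniform in $k$.

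\begin{theorem}\label{thm:stable}
On a set of full measure the following holds for every solution $y$ of \eqref{eq:y} with $y(0)\ne0$. Let $\lambda=\limsup_{t\to\infty}\frac1t\log\|y(t)\|$.
\begin{itemize}
\item[(i)] We have $\lambda>-\infty$.
\item[(ii)] If $\lambda<0$, then $\lambda=\mu_i$ for some $i$, and there is a $u\in E^i_\omega\setminus\{0\}$ with
\[
\limsup_{t\to\infty}\frac1t\log\|y(t)-J_{0,t}u\|<\mu_i .
\]
\end{itemize}
\end{theorem}

\begin{proof}
Fix $h>0$ with $e^{(\E Z(0)+1)h}<21/20$, and let $X$ be given by Proposition \ref{prop:unif} with $\epsilon=\nu h/(40\pi)$. We write
\[
y_n=y(nh),\qquad S_{i,n}=J_{ih,nh},\qquad r_n=y_{n+1}-S_{n,n+1}y_n ,
\]
and we abbreviate $\Pi_k(nh)$ to $\Pi^n$ once $k$ is chosen. Inverses of $S_{i,n}$ are taken on $U_k$. In this proof $C$ may depend on $\omega$ and $y$, but not on $k$, $n$ or $i$. By Birkhoff's theorem, $\sum_{i\le n}X(\theta_{ih}\omega)\le Cn$ for $n\ge1$. By \eqref{eq:rem}, $\|r_n\|\le e^{o(n)}\|y_n\|^2$.

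We start with (i). Suppose that $\lambda=-\infty$ and put $\ell_n=-\log\|y_n\|$. Then $\ell_n/n\to\infty$, and $\ell_n\ge0$ for all $n$ beyond some $n_0\geq1$. By \eqref{eq:rem}, $\int_0^\infty\|y\|_1^2<\infty$. So Lemma \ref{lem:y} gives
\[
\ell_n\le Ce^{(\E Z(0)+1)hn}.
\]
Let $\hat\ell$ be the greatest convex minorant of $(\ell_n)_{n\ge n_0}$. Its increments tend to infinity. By the choice of $h$, there are infinitely many $m$ with $\alpha:=\hat\ell_{m+1}-\hat\ell_m\le\hat\ell_m/20$. For such an $m$ let $n>m$ be the next index with $\hat\ell_n=\ell_n$. We obtain pairs $(n,\alpha)$, with both entries arbitrarily large, such that
\begin{equation}\label{eq:tangent}
\alpha\le\ell_n/20\qquad\text{and}\qquad\ell_i\ge\ell_n+\alpha(i-n)\quad\text{for all }i\ge n_0 .
\end{equation}

For large $\alpha$ we can choose $k\in\mathcal G$ with $1.45\,\alpha\le\nu hk/\pi\le1.55\,\alpha$. Proposition \ref{prop:unif} then gives, for $i\le j$ and $j\ge1$,
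\[
\|S_{i,j}^{-1}\Pi^j\|\le e^{1.6\alpha(j-i)+0.1\alpha+Cj},\qquad\|S_{i,j}(1-\Pi^i)\|\le e^{-1.4\alpha(j-i)+0.1\alpha+Cj}.
\]
Since $y$ decays superexponentially, $S_{n,j}^{-1}\Pi^jy_j\to0$ as $j\to\infty$. Hence
\[
\Pi^ny_n=-\sum_{i\ge n}S_{n,i+1}^{-1}\Pi^{i+1}r_i .
\]
By \eqref{eq:tangent}, for large $\alpha$,
\[
\|\Pi^ny_n\|\le\sum_{i\ge n}e^{1.7\alpha+Ci-2\ell_n-0.4\alpha(i-n)}\le2e^{1.7\alpha+Cn-2\ell_n}.
\]
The other component is
\[
(1-\Pi^n)y_n=S_{n_0,n}(1-\Pi^{n_0})y_{n_0}+\sum_{n_0\le i<n}S_{i+1,n}(1-\Pi^{i+1})r_i .
\]
From \eqref{eq:tangent} and $\ell_i\ge0$ we get $2\ell_i+1.4\alpha(n-i)\ge1.4\ell_n$ and $\alpha(n-n_0)\ge\ell_n-\ell_{n_0}$. So each term has norm at most $e^{1.5\alpha+Cn-1.4\ell_n}$. Adding the two components gives
\[
e^{-\ell_n}\le e^{1.7\alpha+Cn-1.4\ell_n}.
\]
Since $\alpha\le\ell_n/20$, this means $\ell_n\le Cn$. That contradicts $\ell_n/n\to\infty$ and proves (i).

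For (ii) we take $h=1$ in the above notation. Choose $k\in\mathcal G\cup\{0\}$ with $\lambda_k\ge\lambda>\lambda_{k+1}$, where $\lambda_0=\infty$ and $\Pi_0=0$. For this fixed $k$ and every $\eta>0$, the multiplicative ergodic theorem provides the bounds
\[
\|S_{i,j}(1-\Pi^i)\|\le C_\eta e^{\lambda_{k+1}(j-i)+\eta j},\qquad\|S_{i,j}^{-1}\Pi^j\|\le C_\eta e^{-\lambda_k(j-i)+\eta j}
\]
for $0\le i\le j$, see \cite[Section 2.1]{GVR23}. Since $\|r_i\|\le e^{2\lambda i+o(i)}$ and $2\lambda<\lambda_k$, the series
\[
u=\Pi^0y_0+\sum_{i\ge0}S_{0,i+1}^{-1}\Pi^{i+1}r_i
\]
converges in $U_k$. Moreover,
\[
y_n-S_{0,n}u=S_{0,n}(1-\Pi^0)y_0+\sum_{i<n}S_{i+1,n}(1-\Pi^{i+1})r_i-\sum_{i\ge n}S_{n,i+1}^{-1}\Pi^{i+1}r_i .
\]
The right-hand side has growth rate at most $\max(\lambda_{k+1},2\lambda)<\lambda$. By \eqref{eq:rem}, the same holds for $y(t)-J_{0,t}u$ at real times. Thus $J_{0,t}u$ has growth rate $\lambda$. In particular $u\ne0$ and $k\ge1$. Non-zero vectors of $U_k$ have growth rate at least $\lambda_k\ge\lambda$. Hence $\lambda=\lambda_k$, and $u$ lies in the Oseledets space of this exponent.
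\end{proof}

\end{document}
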